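\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\title{Uniform Vanishing of Veronese and Adjoint Syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ol}{\overline}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\maketitle

\section*{Introduction}

We show that the effective non-vanishing range for Veronese syzygies is sharp up to a logarithmic change of the twist. This holds at both ends of every row of the Betti table, and it is uniform in the twist, which may grow as fast as the degree. A vanishing theorem for adjoint syzygies of arbitrary smooth varieties follows.

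We work over $\mathbb C$. For a smooth projective variety $X$, a very ample line bundle $L$ and a divisor $B$, put
\[K_{p,q}(X,B;L)=\operatorname{Tor}_p^{\operatorname{Sym}H^0(L)}\Big(\bigoplus_m H^0(X,B+mL),\ \mathbb C\Big)_{p+q}.\]
We write $K_{p,q}(n,b;d)$ for $K_{p,q}(\P^n,\O(b);\O(d))$, and set $r_d=\binom{d+n}{n}-1$. For $1\le q\le n$, let
\begin{align*}
p_-(b)&=\binom{d+q}{q}-\binom{d-b-1}{q}-q,\\
p_+(b)&=\binom{d+n}{n}-\binom{d+n-q}{n-q}+\binom{b+n}{n-q}-q-1.
\end{align*}
Ein and Lazarsfeld \cite[Thm.~6.1]{EL} (see also \cite{EEL}) proved that if $0\le b\le d-q-1$, then
\[K_{p,q}(n,b;d)\ne0\quad\text{for}\quad p_-(b)\le p\le p_+(b).\]
Zhou \cite{Z} extended this statement, for large $d$, to adjoint divisors on any smooth variety. Ein and Lazarsfeld conjectured that the Veronese groups vanish for all other $p$; see \cite[\S2]{ELs}. The closest earlier results are the following.
\begin{itemize}
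\item For $q=n$ the conjecture follows from duality and Green's vanishing theorem \cite{G}.
\item Park \cite{P1,P2} proved that for fixed $b$, row $q$ begins at $\Theta(d^{q-1})$ and ends at $r_d-\Theta(d^{n-q})$. These results determine the orders of growth but not the leading coefficients.
\item For $q=2$ and $b=0$ the lower endpoint is the conjecture of Ottaviani and Paoletti \cite{OP} that $\O(d)$ satisfies $N_{3d-3}$. Bruns, Conca and R\"omer \cite{BCR} proved $N_{d+1}$, and Vu \cite{V} recently settled the case $d=4$.
\end{itemize}

We prove:

\begin{thm*}
For each $n$ there is a constant $C$ with the following property. Let $1\le q\le n$ and $0\le b\le d-q-1$, and put $\ell=\lceil C\log d\,\rceil$. Then
\[K_{p,q}(n,b;d)=0\qquad\text{if}\quad p<p_-(b-\ell)\quad\text{or}\quad p>p_+(b+\ell).\]
\end{thm*}

Together with a shorter argument for $b$ close to $0$ or to $d$, this determines both ends of every row asymptotically.

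\begin{cor*}
Fix $n$ and $q$. Let $p_{\min}$ and $p_{\max}$ be the least and greatest $p$ with $K_{p,q}(n,b;d)\neq0$. As $d\to\infty$,
\[\frac{p_{\min}+q}{p_-(b)+q}\to1\qquad\text{and, if }q<n,\qquad \frac{r_d-q-p_{\max}}{r_d-q-p_+(b)}\to1,\]
uniformly in $0\le b\le d-q-1$. In particular, if $b/d\to\beta\in(0,1)$, then
\[p_{\min}\sim\big(1-(1-\beta)^q\big)\frac{d^q}{q!}\qquad\text{and, if }q<n,\qquad r_d-p_{\max}\sim\big(1-\beta^{n-q}\big)\frac{d^{n-q}}{(n-q)!}.\]
\end{cor*}

For instance, take $n=3$ and $b=\lfloor d/2\rfloor$. The resolution has length about $d^3/6$, and the theorem gives two endpoints:
\begin{itemize}
\item the weight two row begins at $\frac38d^2+O(d\log d)$;
\item the weight one row ends at $r_d-\frac38d^2+O(d\log d)$.
\end{itemize}
The exact conjecture is the statement of the theorem with $\ell=0$, and we do not prove it.

The difficulty with a growing twist is the term $\binom{d-b-1}{q}$, which then has the same order as $\binom{d+q}{q}$. On $\P^q$, Green's argument produces this term by imposing general points on a linear system. For $n>q$ those points would have to lie on a $q$-plane that is not given to us. We never choose the points. Instead we lower $d$ along a hyperplane, record how many conditions accumulate there, and divide by the equation of the hyperplane once there are enough. This is modeled on the Horace method \cite{H} and its differential version \cite{AH}. As in \cite{EL,P1}, a hyperplane section is also used to lower $q$. The obstructions are cohomology classes supported on the hyperplane. A curvature estimate and a highest weight argument exclude them for about $\varepsilon d$ consecutive steps. We then restart at the cost of one unit of twist, which is the source of the logarithm.

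The proofs occupy \S1. In \S2 we turn to adjoint syzygies and to the examples of \cite{Z}.

\section{Proof of the main result}

Let $U=H^0(\P^n,\O(1))$ and $V_d=S^dU$, and let $M_d$ be the kernel of $V_d\otimes\O\to\O(d)$. For $b\ge0$ and $1\le q\le n$ one has \cite[Prop.~1.1]{Z}
\begin{equation}\label{koszul}
K_{p,q}(n,b;d)=H^q\big(\wedge^{p+q}M_d(b)\big).
\end{equation}
Since $\det M_d=\O(-d)$, Serre duality gives
\begin{equation}\label{dual}
K_{p,q}(n,b;d)^*=H^{n-q}\big(\wedge^{r_d-p-q}M_d(d-b-n-1)\big).
\end{equation}
Twists are always applied after taking exterior powers.

The induction requires products
\[F=\bigotimes_{\alpha\in I}\wedge^{w_\alpha}M_{d_\alpha},\qquad d_\alpha\ge1,\quad w_\alpha\ge0.\]
The list of factors, including those with $w_\alpha=0$, is part of the data. Define
\[g_q(c)=\binom{c+q}{q}\ \text{ for }c\ge0,\qquad g_q(c)=c+1\ \text{ for }c<0.\]
For $q\ge2$ and every integer $c$,
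\begin{equation}\label{pascal}
g_q(c)-g_q(c-1)\ge\max\{1,\,g_{q-1}(c)\}.
\end{equation}
Put
\[\sigma(F)=\sum d_\alpha,\quad w(F)=\sum w_\alpha,\quad D(F)=\max d_\alpha,\quad h_q(F)=\sum\big(g_q(d_\alpha)-1-w_\alpha\big).\]
When $n=q$, the number $h_q(F)$ counts the general points in Green's argument.

\begin{defn}
We call $F$ \emph{$j$-admissible} if $I$ is a nonempty finite subset of $\mathbb Z_{\ge0}^j$ closed under the coordinatewise map $\alpha\mapsto\lfloor\alpha/2\rfloor$, and $d_\alpha=D(F)-|\alpha|$. A single exterior power is $0$-admissible.
\end{defn}

We will deduce the main theorem from the following statement.

\begin{thm}\label{tech}
Fix $1\le q\le n$ and $j\ge0$. There is a constant $C$ such that for every $j$-admissible $F$ on $\P^n$ and all integers $c,\ell$ with $h_q(F)\ge g_q(c)$ and $\ell\ge C\log(2D(F))$,
\[H^i\big(F(\sigma(F)-c+\ell)\big)=0\qquad\text{for all }i\ge q.\]
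\end{thm}

We begin with two rough estimates.

\begin{lem}\label{curv}
There is a constant $C_0$, depending only on $n$, such that if $1\le i\le n$ and $H^i\big(\P^n,(\bigotimes_a\wedge^{k_a}M_{e_a})(t)\big)\ne0$, then
\[t+n+1\le C_0\sum_a\min\{k_ae_a^{1-i},\ e_a\}.\]
\end{lem}

\begin{proof}
Use the Fubini--Study metric, with coordinates $z_1,\dots,z_n$ at a point $x$ in which the curvature of $\O(1)$ is $\sum dz_a\wedge d\bar z_a$. Say that a Hermitian bundle with curvature $\sum\Theta_{ab}\,dz_a\wedge d\bar z_b$ has \emph{loss at most $\gamma$} if everywhere
\[\sum_{|S|=i-1}\ \sum_{a,b}\langle\Theta_{ab}u_{aS},u_{bS}\rangle\ge-i\gamma|u|^2\]
for all $(n,i)$-forms $u$ with values in the bundle. Losses add under tensor products and pass to orthogonal holomorphic summands. By the Bochner--Kodaira--Nakano inequality \cite[Ch.~VII]{D}, a bundle $E$ of loss at most $\gamma$ has $H^i(E(t))=0$ when $t+n+1>\gamma$. So it suffices to give $\wedge^kM_e$ one metric of loss $O(ke^{1-i})$ and another of loss $O(e)$.

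Filter $V_e\otimes\O$ by order of vanishing at $x$, and split the filtration orthogonally for a $U(n+1)$-invariant inner product. As smooth bundles,
\[V_e\otimes\O=\bigoplus_{s=0}^eE_s,\qquad M_e=\bigoplus_{s=1}^eE_s,\qquad E_s=S^s\Omega^1\otimes\O(e).\]
Identify the fiber of $E_s$ with the forms of degree $s$ in $z$, normed so that $\partial_a$ is adjoint to $z_a$. By invariance under the stabilizer of $x$, the off-diagonal part $\mathsf B$ of $\bar\partial$ maps $E_s$ to $E_{s+1}$ by a multiple of $\sum z_a\,d\bar z_a$. Let $\tau_s$ be the squared modulus of this multiple. Invariance also makes the curvature block diagonal. It is therefore the curvature of $\bigoplus E_s$ minus $\mathsf B\wedge\mathsf B^*+\mathsf B^*\wedge\mathsf B$. On $E_s$ this reads
\[\Theta_{ab}=(e-s)\delta_{ab}-z_b\partial_a+\tau_{s-1}z_b\partial_a-\tau_s(\delta_{ab}+z_b\partial_a).\]
Flatness of $V_e\otimes\O$ forces $\tau_s=e-s$. The same formula holds on $M_e$ with $\tau_0=\tau_e=0$. By rescaling the metrics of the $E_s$ we can give $\tau_1,\dots,\tau_{e-1}$ any positive values.

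Put $\beta_s=e-s-\tau_s$, so that $\beta_0=e$ and $\beta_e=0$. Then on $E_s$
\[\Theta_{ab}=\beta_s\delta_{ab}-(\beta_{s-1}-\beta_s)z_b\partial_a.\]
The quadratic form attached to $z_b\partial_a$ is $|\mathsf Cu|^2$, where $\mathsf C=\sum\partial_a\iota_a$ and $\iota_a$ contracts $d\bar z_a$. Since $\mathsf C\mathsf C^*+\mathsf C^*\mathsf C=s+n-i$, the curvature form on $E_s$ is at least
\begin{equation}\label{loss}
\big(i\beta_s-(n+s)(\beta_{s-1}-\beta_s)\big)|u|^2
\end{equation}
whenever $\beta_{s-1}\ge\beta_s$.

For the first metric take
\[\phi_s=\prod_{l=1}^s\frac{n+l}{n+l+i},\qquad \gamma=\frac{e\phi_e}{1-\phi_e}=O(e^{1-i}),\qquad \beta_s=(e+\gamma)\phi_s-\gamma.\]
The sequence $\beta_s$ decreases from $e$ to $0$ and is strictly convex, so $\tau_1,\dots,\tau_{e-1}>0$. The expression \eqref{loss} equals $-i\gamma|u|^2$ for every $s$. Hence $\wedge^kM_e$ has loss at most $k\gamma$.

For the second metric take $\beta_s=0$ for $s\ge1$. The curvature is then supported on $E_1$ and has size $O(e)$. At most $n$ factors of a wedge lie in $E_1$, so $\wedge^kM_e$ has loss $O(e)$.
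\end{proof}

We take $C_0$ large enough to serve on $\P^{n-1}$ as well.

\begin{lem}\label{num}
Fix $q\ge2$ and $j$. Let $F$ be $j$-admissible with $h_q(F)\ge g_q(c-1)$, and put $D=D(F)$. Then $c\le\sigma(F)$. Suppose that $D$ is large, and let $t=\sigma(F)-c+\ell$ with $\ell\ge1$. Then $w(F)=O(tD^{q-1})$, and if $F$ has at least two factors, then $t\ge\sigma(F)/10$.
\end{lem}

\begin{proof}
Write $\sigma=\sigma(F)$ and $h=h_q(F)$. The polynomial $f(x)=\binom{x+q}{q}-1$ has nonnegative coefficients and no constant term. Thus $h\le\sum f(d_\alpha)\le f(\sigma)<g_q(\sigma)$, which gives $c\le\sigma$. If there is one factor, then
\[w(F)\le g_q(D)-g_q(c-1)\le t\,g_{q-1}(D).\]

Otherwise repeated halving gives $\alpha\in I$ with $1\le|\alpha|\le j$, so $x=\sigma/D\ge3/2$. We have $h+w(F)=\sum f(d_\alpha)\le xf(D)$. Hence $c-1\le x^{1/q}(D+q)$, and so $c\le0.9\,\sigma$ for large $D$. Finally, $h\ge g_q(c-1)\ge c\ge-t$, so $w(F)\le xf(D)+t=O(tD^{q-1})$.
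\end{proof}

Now fix $0\neq y\in U$, with zero locus $H$, and let $Q=U/\mathbb Cy$. Let $\Gamma\subset\GL(U)$ be the stabilizer of the line $\chi=\mathbb Cy$. Equivariantly, $\O(H)=\O(1)\otimes\chi^{-1}$. Write $\ol V_e=S^eQ$, and let $\ol M_e$ be the corresponding kernel bundle on $H$. There are $\Gamma$-equivariant exact sequences
\begin{gather}
0\to\chi\otimes V_{e-1}\otimes\O_H\to M_e|_H\to\ol M_e\to0,\label{res}\\
0\to\chi\otimes M_{e-1}\to M_e\to\Sigma_e\to0,\qquad \Sigma_e=\ker\big(\ol V_e\otimes\O_{\P^n}\to\O_H(e)\big).\label{lower}
\end{gather}

All representations below are rational and finite dimensional. The invariants of the unipotent radical of $\Gamma$ in $S_\lambda U$ are $\chi^{\lambda_1}\otimes S_{(\lambda_2,\dots,\lambda_{n+1})}Q$, and $\lambda_2+\dots+\lambda_{n+1}\le n\lambda_1$. So if $Y$ is a $\GL(Q)$-module on which the scalars act with weight greater than $n\tau$, then
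\begin{equation}\label{weight}
\Hom_\Gamma(Y\otimes\chi^\tau,N)=0\quad\text{for every }\GL(U)\text{-module }N.
\end{equation}

\begin{defn}
Fix $q$. A $\Gamma$-equivariant coherent sheaf $\E$ is \emph{$\tau$-negligible} if $H^i(\E)=0$ for $i>q$, and
\[\Hom_\Gamma\big(H^q(\E)\otimes Y\otimes\chi^{\tau'},N\big)=0\]
for all $\tau'\le\tau$, all polynomial $\GL(Q)$-modules $Y$ and all $\GL(U)$-modules $N$.
\end{defn}

An extension of $\tau$-negligible sheaves is $\tau$-negligible, because $H^q$ is right exact on such an extension. If $\E$ is $\tau$-negligible, then $\E\otimes Y\otimes N\otimes\chi^a$ is $(\tau-a)$-negligible. A $\GL(U)$-equivariant sheaf that is $0$-negligible has $H^i=0$ for all $i\ge q$.

We also need a local description of some sheaves along $H$. Let $\xi$ be a local equation of $H$. Choose a local frame $v_0,v_1,\dots$ of $\ol V_e\otimes\O$ such that $v_1,v_2,\dots$ restrict to a frame of $\ol M_e$. Then $\xi v_0,v_1,\dots$ is a frame of $\Sigma_e$. For a vector space $Y=\bigotimes_a\wedge^{k_a}\ol V_{e_a}$, we obtain a frame of $Y\otimes\O$ consisting of monomials. The \emph{type} of a monomial is the set $Z$ of factors in which $v_0$ does not occur.

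A \emph{lattice} in $Y$ is a $\Gamma$-stable subsheaf of $Y\otimes\O(\infty H)$ that equals $Y\otimes\O$ off $H$, and is spanned near $H$ by the monomials multiplied by $\xi^{-p(Z)}$, for some function $p\ge0$ of the type. The quotient of two nested lattices, filtered by pole order and then by $|Z|$, has graded pieces that are sums of sheaves
\begin{equation}\label{pieces}
\O(xH)|_H\otimes\bigotimes_{a\in Z}\wedge^{k_a}\ol M_{e_a}\otimes\bigotimes_{a\notin Z}\wedge^{k_a-1}\ol M_{e_a}(e_a),\qquad x\ge1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{tech}]
We use induction on $q$. Each $M_d$ is $1$-regular, so in characteristic zero $F$ is $w(F)$-regular. For $q=1$ the hypothesis says $\sigma(F)-c>w(F)$, and the result follows.

Let $q\ge2$, and write $g=g_q$. We choose constants $0<\theta,\varepsilon\le1/4$ and large constants $D_*,K$, in this order, depending only on $n,q,j$. Put
\[\Lambda(F)=K\log(2D(F))+\log_2\max\{w(F),\tfrac12\}.\]
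If $F\ne0$, then $w(F)\le D(F)^j\dim V_{D(F)}$, so $\Lambda(F)=O(\log(2D(F)))$. It is thus enough to prove the vanishing for $\ell\ge\Lambda(F)$, which we do by induction on $D(F)$.

The twist $\sigma(F)-c+\ell$ is at least $\ell$, by Lemma \ref{num}. This settles the case $w(F)=0$. For large $K$ it also settles the case $D(F)\le D_*$, by Lemma \ref{curv}.

Now fix $F_0=\bigotimes_{\alpha\in I}\wedge^{w_\alpha}M_{d_\alpha}$ with $D=D(F_0)>D_*$ and $w=w(F_0)\ge1$, and fix $\ell\ge\Lambda(F_0)$. Set
\[w'=w+|I|,\qquad F\tw c=F(\sigma(F)-c+\ell).\]

\smallskip
\emph{Step 1: a stronger statement.}
A \emph{tail} $T$ of depth $J$ consists of an integer $0\le J_1\le J$ and integers $k_{\alpha,l}\ge0$, for $\alpha\in I$ and $J_1\le l<J$ with $d_\alpha>l$. The entry $k=k_{\alpha,l}$ has degree $e=d_\alpha-l$. We \emph{discard} it if $e\le\theta D$ and $k>g_{q-1}(e)$. Using only the remaining entries, define
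\begin{gather*}
Y_T=\bigotimes\wedge^k\ol V_e,\qquad \mathcal P_T=\O(H)|_H\otimes\bigotimes\wedge^{k-1}\ol M_e(e),\\
G_T=\ker\big(Y_T\otimes\O(H)\to\mathcal P_T\big),\qquad \delta(T)=\sum\big(g_{q-1}(e)-k\big).
\end{gather*}
Thus $G_T$ is the lattice with $p(Z)=\min\{1,|Z|\}$. Discarding entries only increases $\delta(T)$. For the empty tail, $G_T=\O$.

A \emph{state} of depth $J$, where $0\le J\le\varepsilon D$, is a triple $(F,T,c)$. Here $F$ is a product of exterior powers of the bundles $M_{d_\alpha-J}$, one for each $\alpha\in I$ with $d_\alpha>J$, and $T$ is a tail of depth $J$. We require
\begin{gather}
w(F)\ge w/2,\qquad w(F)+\sum k_{\alpha,l}\le w,\notag\\
h_q(F)\ge g(c-1),\qquad h_q(F)+\delta(T)\ge g(c).\label{state}
\end{gather}
Such an $F$ is $j$-admissible. We prove the following by descending induction on $J$.

\smallskip
\noindent\textbf{Claim.} \emph{For every state of depth $J$, the sheaf $F\tw c\otimes G_T$ is $Jw'$-negligible.}
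\smallskip

The case $J=0$, $F=F_0$ is the vanishing we want.

Fix a state. Let $m$ be the number of factors of $F$, and put $\rho=\sum g_{q-1}(d_\alpha-J)$, the sum running over those factors. The sequences \eqref{lower} give an increasing filtration $\mathcal F_k$ of $F\tw c$ by the total exterior degree in the bundles $\Sigma$. Its graded pieces are
\begin{equation}\label{gr}
\mathcal F_k/\mathcal F_{k-1}=\bigoplus_{|\kk|=k}F^\kk\tw c\otimes\Sigma^\kk(mH)\otimes\chi^{w(F)-k+m}.
\end{equation}
Here $\Sigma^\kk=\bigotimes\wedge^{k_\alpha}\Sigma_{d_\alpha-J}$. The product $F^\kk$ is obtained from $F$ by lowering each degree by one and each exponent by $k_\alpha$. A factor that reaches degree zero must reach exponent zero, and it is then omitted.

The exponent of $\chi$ in \eqref{gr} is at most $w'$. The sheaf $\Sigma^\kk(mH)$ is the lattice with $p(Z)=|Z|$ in $Y^\kk=\bigotimes\wedge^{k_\alpha}\ol V_{d_\alpha-J}$. By Pascal's identity,
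\begin{equation}\label{holes}
h_q(F^\kk)=h_q(F)-\delta,\qquad\text{where }\delta=\rho-|\kk|.
\end{equation}

\smallskip
\emph{Step 2: sheaves supported on $H$.}
We show the following.
\begin{enumerate}[(a)]
\item For nested lattices $\mathcal A\subset\mathcal A'$ in $Y^\kk\otimes Y_T$, the sheaf $F^\kk\tw c\otimes(\mathcal A'/\mathcal A)$ is $(J+1)w'$-negligible.
\item $H^i(F^\kk\tw c)=0$ for $i>q$.
\end{enumerate}

Let $t=\sigma(F)-c+\ell$. Halving is at most $2^j$-to-one, so at least $2^{-j}|I|$ of the $d_\alpha$ exceed $D/2$. Hence $\sigma(F)\ge2^{-j-2}|I|D$. If $|I|\ge2$, then $F$ also has at least two factors, since $I$ contains some $\alpha$ with $1\le|\alpha|\le j$. Lemma \ref{num} therefore gives a constant $C_1$, independent of $\theta$ and $\varepsilon$, such that
\begin{equation}\label{size}
w'\le C_1tD^{q-1},\qquad\text{and}\qquad |I|D\le C_1t\ \text{ if }|I|\ge2.
\end{equation}
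Since $D$ is large and $t\ge\ell\ge2$, in all cases $m\le t/2$.

By \eqref{res} and \eqref{pieces}, the sheaf in (a) is filtered by sheaves $\mathcal B\otimes N\otimes\chi^{a}$. Here $a\le w$, $N$ is a $\GL(U)$-module, and
\[\mathcal B=\Big(\bigotimes_s\wedge^{k_s}\ol M_{e_s}\Big)(t'),\qquad t'\ge t-m\ge t/2,\qquad\sum k_s\le w.\]
There are at most two factors for each factor of $F$, and one for each undiscarded entry of $T$. It suffices to show that $\mathcal B$ is $(J+2)w'$-negligible.

Call a factor \emph{small} if $e_s\le\theta D$. There are none if $|I|=1$. Otherwise we use $g_{q-1}(e)\le qe^{q-1}$ and the rule for discarding entries. For $i\ge q$, the small factors contribute at most
\[2|I|\theta D+qJ|I|\le(2\theta+q\varepsilon)C_1t\]
to the sum in Lemma \ref{curv}. Choose $\theta$ and $\varepsilon$ so that this is at most $t/(4C_0)$. Then $H^i(\mathcal B)\neq0$ implies
\[\sum_{e_s>\theta D}k_s\ge\frac{t(\theta D)^{i-1}}{4C_0}.\]
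For $i>q$ this contradicts \eqref{size} when $D_*$ is large. The same estimate on $\P^n$ proves (b). For $i=q$ it gives
\[\sum k_se_s\ge\frac{t(\theta D)^q}{4C_0}>n(\varepsilon D+2)C_1tD^{q-1}\ge n(J+2)w',\]
once $\varepsilon$ is small compared with $\theta^q$ and $D_*$ is large. The scalars of $\GL(Q)$ act on $H^q(\mathcal B)$ with weight $t'+\sum k_se_s$. So \eqref{weight} proves (a).

\smallskip
\emph{Step 3: allowing poles.}
Put
\[\delta_1=h_q(F)-g(c-1),\qquad\delta_2=h_q(F)-g(c-2),\]
so that $0\le\delta_1<\delta_2$. Choose a local frame of each $M_e$ consisting of a frame of $\chi\otimes M_{e-1}$ and lifts of $\xi v_0,v_1,v_2,\dots$. This gives a monomial frame of $F\tw c$. For such a monomial, let $a$ be the total number of lifts of $v_1,v_2,\dots$ that occur in it, and put $\eta=\rho-m-a$. Let $\mathcal F^+\supset F\tw c$ be the sheaf in which this monomial is allowed a pole of order
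\[\pi(\eta)=\begin{cases}0&\text{if }\eta<\delta_1,\\ \max\{1,\ \eta-\delta_2+2\}&\text{if }\eta\ge\delta_1.\end{cases}\]
The function $\pi$ is nondecreasing, with steps of size at most one.

To see that $\mathcal F^+$ is well defined and $\Gamma$-stable, let $\Phi\subset F\tw c$ be obtained by replacing each $M_e$ with $\ker(M_e\to\ol M_e)$. It is spanned by the monomials multiplied by $\xi^a$. Hence
\[\mathcal F^+=F\tw c+\Big(F\tw c(H)\cap\Phi\big((\rho-m-\delta_1+1)H\big)\Big)+\Phi\big((\rho-m-\delta_2+2)H\big).\]

Set $\E=F\tw c\otimes G_T$ and $\E^+=\E+\mathcal F^+\otimes Y_T$. We show that
\begin{equation}\label{iso}
H^q(\E)\to H^q(\E^+)\quad\text{is an isomorphism.}
\end{equation}
Filter $\E^+/\E$ by pole order and then by \eqref{res}. The graded pieces are sums of sheaves of two kinds.

For simple poles, the coefficient is $\mathcal P_T$ and $\eta\ge\delta_1$. The pieces are $\ol F(\sigma(\ol F)-(c-1)+\ell)$, where
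\[\ol F=\bigotimes_\alpha\wedge^{a_\alpha}\ol M_{d_\alpha-J}\otimes\bigotimes_T\wedge^{k-1}\ol M_e,\qquad\sum a_\alpha=a.\]
By \eqref{state} and \eqref{pascal},
\[h_{q-1}(\ol F)=\eta+\delta(T)\ge g(c)-g(c-1)\ge g_{q-1}(c-1).\]
Index the factors of $\ol F$ by $(\alpha,l-J_1)$, with $l=J$ for those in the first product. Halving an index gives degree at least $(D-J_1)/2>\theta D$, so it never gives a discarded entry. Thus $\ol F$ is $(j+1)$-admissible.

For poles of order $x\ge2$, the coefficient is $Y_T\otimes\O(xH)|_H$ and $\eta\ge\delta_2$. The pieces are $\ol F(\sigma(\ol F)-(c-1)+\ell+x-1)$, where now $\ol F=\bigotimes\wedge^{a_\alpha}\ol M_{d_\alpha-J}$. This product is $j$-admissible, and
\[h_{q-1}(\ol F)=\eta\ge g(c-1)-g(c-2)\ge g_{q-1}(c-1).\]

In both cases $D(\ol F)\le D$ and $\ell\ge K\log(2D)$. For large $K$, the theorem for $q-1$ on $H$ gives $H^i(\E^+/\E)=0$ for $i\ge q-1$. This proves \eqref{iso}.

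\smallskip
\emph{Step 4: the graded pieces.}
Let $k_*=\rho-\delta_1-1$, so that $|\kk|\le k_*$ exactly when $\delta>\delta_1$. Put $\mathcal S=\mathcal F^+\cap\mathcal F_{k_*}(\infty H)$. We show that
\begin{equation}\label{two}
\big(F\tw c/\mathcal F_{k_*}\big)\otimes G_T\quad\text{and}\quad\mathcal S\otimes Y_T\quad\text{are $Jw'$-negligible.}
\end{equation}

Apart from the power of $\chi$ in \eqref{gr}, the graded pieces of both sheaves are sums of sheaves $F^\kk\tw c\otimes\mathcal A'$, with $\mathcal A'$ a lattice in $Y^\kk\otimes Y_T$. By Step 2(a), it suffices to find one sublattice $\mathcal A\subset\mathcal A'$ for which $F^\kk\tw c\otimes\mathcal A$ is $(J+1)w'$-negligible. We suppress constant tensor factors, which come from $Y_T$ or from discarded entries.

For the first sheaf, $\mathcal A'=\Sigma^\kk(mH)\otimes G_T$. For the second, a monomial of type $Z$ in $Y^\kk$ has $\eta=\delta-|Z|$, so $\mathcal A'$ is given by
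\begin{equation}\label{order}
p(Z)=|Z|+\pi(\delta-|Z|).
\end{equation}
This is nondecreasing in $|Z|$. There are three cases.

\begin{enumerate}[(i)]
\item Suppose $\delta\le\delta_1$. Let $T'$ be obtained by appending $\kk$ to $T$, with $l=J$. Then $\mathcal A'\supset G_{T'}$. By \eqref{holes}, the triple $(F^\kk,T',c)$ satisfies \eqref{state}.

\item Suppose $\delta_1<\delta\le\delta_2$. Let $T'$ be the tail consisting of $\kk$ alone, with $J_1=J$. In \eqref{order} we have $p(\emptyset)\ge1$, and $p(Z)\ge2$ for $Z\ne\emptyset$. Thus $\mathcal A'\supset G_{T'}(H)$. Moreover $h_q(F^\kk)\ge g(c-2)$, and $h_q(F^\kk)+\delta(T')\ge h_q(F)\ge g(c-1)$. So the triple $(F^\kk,T',c-1)$ satisfies \eqref{state}.

\item Suppose $\delta=\delta_2+x$ with $x\ge1$. Then $\mathcal A'\supset Y^\kk\otimes\O((x+2)H)$, and
\[h_q(F^\kk)=g(c-2)-x\ge g(c-2-x).\]
By the induction on $D$, the sheaf $F^\kk\tw{c-2-x}$ has no cohomology in degrees $\ge q$. This finishes case (iii).
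\end{enumerate}

In cases (i) and (ii), call the resulting triple $(F^\kk,T',c')$. If it is a state, the Claim at depth $J+1$ applies; the extra factor $\chi^{-1}$ in case (ii) does no harm.

If it is not a state, then $J+1>\varepsilon D$ or $w(F^\kk)<w/2$. Taking $K\ge1/\varepsilon$, we get $\Lambda(F^\kk)\le\ell-1$ in either case. We have $h_q(F^\kk)\ge g(c'-1)$ and
\[F^\kk\tw{c'}=F^\kk\big(\sigma(F^\kk)-(c'-1)+(\ell-1)\big).\]
By the induction on $D$, this sheaf has no cohomology in degrees $\ge q$. We then use the sublattice $Y_{T'}\otimes\O$ in place of $G_{T'}$. This proves \eqref{two}.

\smallskip
\emph{Step 5: conclusion.}
Let $\E_1=\mathcal F_{k_*}\otimes Y_T\subset\E$. By Step 2(a) and \eqref{two}, the quotient $\E/\E_1$ is $Jw'$-negligible. By Step 2(a) and (b), $H^i(\E_1)=0$ for $i>q$. Hence $H^i(\E)=0$ for $i>q$, and
\[H^q(\E_1)\to H^q(\E)\to H^q(\E/\E_1)\to0\]
is exact. Since $\E_1\subset\mathcal S\otimes Y_T\subset\E^+$, the isomorphism \eqref{iso} shows that the first map factors through $H^q(\mathcal S\otimes Y_T)$.

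Consider a $\Gamma$-map $H^q(\E)\otimes Y\otimes\chi^{\tau'}\to N$ with $\tau'\le Jw'$. By \eqref{two} it vanishes on the image of $H^q(\E_1)$. It therefore descends to $H^q(\E/\E_1)$, and so it is zero. This proves the Claim and the theorem.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $\ell_0=O(\log d)$ be an integer for which Theorem \ref{tech} applies with $j=0$ and every $q\le n$.

In \eqref{koszul}, take $c=d-b+\ell_0$. We find $K_{p,q}(n,b;d)=0$ when
\[p+q<g_q(d)-g_q(d-b+\ell_0).\]
For $q<n$, apply the theorem to \eqref{dual}, with $n-q$ in place of $q$ and $c=b+n+1+\ell_0$. We find $K_{p,q}(n,b;d)=0$ when
\[r_d-p-q<g_{n-q}(d)-g_{n-q}(b+n+1+\ell_0).\]
For $\ell\ge\ell_0+n+1$, these two ranges contain $p<p_-(b-\ell)$ and $p>p_+(b+\ell)$ respectively. Finally, for $q=n$ we have $p_+=r_d-n$, and $\wedge^{p+n}M_d=0$ for larger $p$.
\end{proof}

When the twist in \eqref{koszul} or \eqref{dual} is $O(\log d)$, the corresponding bound is empty. For small twists a single step of the argument suffices. For $t\ge-q$, let $W^n_q(d,t)$ be the least $w$ (possibly $\infty$) such that
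\[H^i\big(\P^n,\wedge^wM_d(t')\big)\neq0\quad\text{for some }i\ge q\text{ and }t'\ge t+q-i.\]
The linear resolution of $M_d$ gives
\begin{equation}\label{W}
W^n_1(d,t)\ge t+2,\qquad W^n_q(d,t+1)\ge W^n_q(d,t)+1.
\end{equation}

\begin{prop}\label{small}
For $2\le q\le n$ there is $\varepsilon'>0$ such that, for large $d$ and all $t\ge-q$,
\[W^n_q(d,t)\ge\min\big\{\varepsilon'd^q,\ W^n_q(d-1,t)+W^{n-1}_{q-1}(d,t+1)\big\}.\]
\end{prop}

\begin{proof}
Let $w$ be less than the right side. For small $\varepsilon'$, Lemma \ref{curv} handles the groups with $i>q$. So let $\E=\wedge^wM_d(t')$ with $t'\ge t$. Define $\mathcal F_k\subset\E$ and $\Phi\subset\E$ as above, and put $\kappa=\min\{w+1,\,W^{n-1}_{q-1}(d,t+1)\}$.

The quotient $(\E+\Phi(\kappa H))/\E$ is filtered by sheaves $\wedge^a\ol M_d(t'+x)$ with $a<\kappa$ and $x\ge1$. These have $H^{q-1}=0$, so $H^q(\E)$ injects into $H^q(\E+\Phi(\kappa H))$.

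The sheaf $\Phi(\kappa H)\cap\mathcal F_\kappa(\infty H)$ contains $\mathcal F_\kappa$. It is filtered by sheaves $\wedge^{w-k}M_{d-1}(t'+\kappa-k)$ with $k\le\kappa$, and these have $H^q=0$ by \eqref{W}. Hence $H^q(\mathcal F_\kappa)\to H^q(\E)$ is zero.

For every $k$, the piece $\mathcal F_k/\mathcal F_{k-1}$ embeds in a sum of copies of $\wedge^{w-k}M_{d-1}(t')$, with cokernel
\[\mathcal Q_k=\chi^{w-k}\otimes\wedge^{w-k}M_{d-1}|_H\otimes\wedge^{k-1}\ol M_d(d+t').\]
By \eqref{res}, $\mathcal Q_k$ is filtered by sheaves $\mathcal B\otimes N\otimes\chi^\tau$, where $\tau\le2w$ and
\[\mathcal B=\wedge^a\ol M_{d-1}\otimes\wedge^{k-1}\ol M_d(d+t').\]
For small $\varepsilon'$, Lemma \ref{curv} gives $H^q(\mathcal B)=0$ and $H^{q+1}(\wedge^{w-k}M_{d-1}(t'))=0$. Thus $H^{q+1}(\mathcal F_k/\mathcal F_{k-1})=0$ for all $k$.

If $H^{q-1}(\mathcal B)\ne0$, the same lemma bounds $a+k-1$ below by a positive constant times $d^{q-1}$. The scalar weight of $H^{q-1}(\mathcal B)$ then exceeds $2nw$. By \eqref{weight}, $H^{q-1}(\mathcal Q_k)$ has no nonzero $\Gamma$-map to a $\GL(U)$-module. For $k>\kappa$ it surjects onto $H^q(\mathcal F_k/\mathcal F_{k-1})$, because $w-k<W^n_q(d-1,t)$. Hence $H^q(\E)=H^q(\E/\mathcal F_\kappa)$ has no such map either. Being a $\GL(U)$-module, it is zero.
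\end{proof}

\begin{proof}[Proof of the corollary]
The non-vanishing theorem of Ein and Lazarsfeld shows that both ratios are at most $1$. By \eqref{koszul} and \eqref{dual}, it remains to prove the following for $1\le q\le n$. If $1\le s\le d$, $t=s-q-1$ and $H^q(\wedge^wM_d(t))\ne0$, then
\[w\ge(1-o(1))\big(g_q(d)-g_q(d-s)\big),\]
uniformly in $s$.

The right side has order $sd^{q-1}$, and Theorem \ref{tech} gives the bound with an error $O(d^{q-1}\log d)$. This suffices for $s\ge\sqrt d$.

For $s=o(d)$ we show that $W^n_q(d,t)\ge(1-o(1))\,sd^{q-1}/(q-1)!$. The case $q=1$ is \eqref{W}. For $q\ge2$ and fixed $\gamma\in(0,1)$, iterating Proposition \ref{small} gives
\[W^n_q(d,t)\ge\min\Big\{\varepsilon'(\gamma d)^q,\ \sum_{\gamma d\le e\le d}W^{n-1}_{q-1}(e,t+1)\Big\}.\]
Now use induction on $q$, and let $\gamma\to0$.
\end{proof}

\section{Examples}

We now apply the vanishing theorem in the setting of \cite{Z}, allowing the adjoint divisor to grow with the embedding.

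\subsection{Adjoint syzygies}
Let $X\subset\P^N$ be a smooth projective variety of dimension $n$, with hyperplane class $A$. Let $B=K_X+bA$ with $n+1\le b\le d$, and fix $1\le q\le n$. The idea of reducing asymptotic vanishing on $X$ to projective spaces is due to Raicu \cite{R}.

\begin{prop}\label{adj}
There is a constant $C$, depending only on $X\subset\P^N$, such that the following hold for large $d$, with $\ell=\lceil C\log d\,\rceil$.
\begin{enumerate}[(i)]
\item $K_{p,q}(X,B;dA)=0$ for $p<\binom{d+q}{q}-\binom{d-b+\ell+q}{q}-q$.
\item Suppose that $X$ contains a linear space $\Pi$ of dimension $q$, and that $B|_\Pi=\O(b')$ with $\ell\le b'\le d-q-1$. Then $K_{p,q}(X,B;dA)\ne0$ for $p=p_-(b')$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be the kernel bundle of $dA$ on $X$, and put $w=p+q$. By \cite[Prop.~1.1]{Z}, $K_{p,q}(X,B;dA)=H^q(\wedge^wM\otimes\O_X(B))$. For large $d$, $M$ is a direct summand of $M_d|_X$.

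A fixed coherent sheaf $\mathcal G$ on $\P^N$ has a finite resolution by sums of line bundles. Theorem \ref{tech} therefore gives, for suitable $C$,
\begin{equation}\label{sheaf}
H^q\big(\wedge^wM_d\otimes\mathcal G(b)\big)=0\quad\text{if}\quad w<g_q(d)-g_q(d-b+\ell).
\end{equation}
Taking $\mathcal G=\omega_X$ proves (i).

In (ii) we have $w\le g_q(d)<g_{q+1}(d)-g_{q+1}(d-2)$, and $b-b'$ is bounded. Apply \eqref{sheaf} with $q+1$ in place of $q$ and $\mathcal G=\omega_X\otimes\mathcal I_{\Pi/X}$. These sheaves form a bounded family, so the constant does not depend on $\Pi$. After enlarging $C$, we find that
\[H^q\big(X,\wedge^wM\otimes\O_X(B)\big)\to H^q\big(\Pi,\wedge^wM|_\Pi(b')\big)\]
is surjective. The target has $K_{p,q}(q,b';d)$ as a summand, and this group is nonzero by the theorem of Ein and Lazarsfeld.
\end{proof}

Suppose that $b/d\to\beta\in(0,1)$. If $X$ contains a $q$-plane, Proposition \ref{adj} shows that row $q$ begins at
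\begin{equation}\label{limit}
\big(1-(1-\beta)^q+o(1)\big)\frac{d^q}{q!}.
\end{equation}
On every other $X$, this is still a lower bound.

\subsection{Products of projective spaces}
Let $X=\P^s\times\P^t$ and $A=\O(1,1)$. The fibers of the two projections are linear spaces. So \eqref{limit} gives the beginning of row $q$ for all $q\le\max\{s,t\}$.

\subsection{Grassmannians}
Let $X=\operatorname{Gr}(k,m)$ in its Pl\"ucker embedding. It contains linear spaces of dimensions $k$ and $m-k$. So \eqref{limit} gives the beginning of row $q$ for all $q\le\max\{k,m-k\}$. On $\operatorname{Gr}(2,4)$, for example, the weight two row begins at $(\beta-\beta^2/2+o(1))\,d^2$. The complete intersections used in \cite{Z} have Hilbert function asymptotic to twice this number.

\begin{thebibliography}{EEL}
\bibitem[AH]{AH} J. Alexander and A. Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. 140 (2000).
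\bibitem[BCR]{BCR} W. Bruns, A. Conca and T. R\"omer, \emph{Koszul homology and syzygies of Veronese subalgebras}, Math. Ann. 351 (2011).
\bibitem[D]{D} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, 2012.
\bibitem[EEL]{EEL} L. Ein, D. Erman and R. Lazarsfeld, \emph{A quick proof of nonvanishing for asymptotic syzygies}, Algebr. Geom. 3 (2016).
\bibitem[EL1]{EL} L. Ein and R. Lazarsfeld, \emph{Asymptotic syzygies of algebraic varieties}, Invent. Math. 190 (2012).
\bibitem[EL2]{ELs} L. Ein and R. Lazarsfeld, \emph{Syzygies of projective varieties of large degree: recent progress and open problems}, arXiv:1605.07477.
\bibitem[G]{G} M. Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. 19 (1984).
\bibitem[H]{H} A. Hirschowitz, \emph{La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables}, Manuscripta Math. 50 (1985).
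\bibitem[OP]{OP} G. Ottaviani and R. Paoletti, \emph{Syzygies of Veronese embeddings}, Compositio Math. 125 (2001).
\bibitem[P1]{P1} J. Park, \emph{Asymptotic vanishing of syzygies of algebraic varieties}, Comm. Amer. Math. Soc. 2 (2022).
\bibitem[P2]{P2} J. Park, \emph{Asymptotic nonvanishing of syzygies of algebraic varieties}, arXiv:2305.15802.
\bibitem[R]{R} C. Raicu, \emph{Representation stability for syzygies of line bundles on Segre--Veronese varieties}, J. Eur. Math. Soc. 18 (2016).
\bibitem[V]{V} T. Vu, \emph{Fourth Veronese embeddings of projective spaces}, arXiv:2612.47758.
\bibitem[Z]{Z} X. Zhou, \emph{Effective non-vanishing of asymptotic adjoint syzygies}, Proc. Amer. Math. Soc. 142 (2014).
\end{thebibliography}
\end{document}
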